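\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\K}{\mathcal{K}}
\newcommand{\monster}{\mathbb{M}}
\newcommand{\dc}{\operatorname{dc}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\dist}{\mathbf{d}}
\newenvironment{prf}[1]{\def\prflab{#1}\par\smallskip\noindent\emph{Proof.} }{\hfill$\square_{\text{\prflab}}$\par\medskip}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Eventual Categoricity in Metric Abstract Elementary Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
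We prove Shelah's eventual categoricity conjecture for \emph{metric abstract elementary classes}, in ZFC. A class categorical in one sufficiently large density character is categorical in all sufficiently large density characters. We do not assume amalgamation, tameness, homogeneity or continuity of types. Amalgamation and uniqueness of limit models, for large models, are among the conclusions.
\end{abstract}

\maketitle

\section{Preliminaries - Why categoricity transfer, and why cubes?}

Morley's theorem \cite{Mo1} has a metric counterpart, due to Ben Yaacov \cite{Be} and to Shelah and Usvyatsov \cite{ShUs}, in which density character takes the place of cardinality. Both proofs use compactness. Metric Abstract Elementary Classes (MAECs) give up compactness, and Hirvonen and Hyttinen \cite{HiHy} proved a categoricity transfer theorem for homogeneous ones. Beyond the homogeneous case, work has concentrated on the tools that such a theorem would need: Ehrenfeucht--Mostowski models \cite{Bo,LiRo}, tameness and stability transfer \cite{BoZa,Za}, and limit models. Villaveces and Zambrano \cite{ViZa} proved uniqueness of limit models from categoricity, a monster model, continuity of types and a superstability assumption. As they recall, categoricity transfer is a main reason for studying limit models in the discrete setting.

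For discrete classes the test question has been Shelah's eventual categoricity conjecture. Transfer from a successor was obtained under amalgamation, or amalgamation and tameness, in \cite{Sh394,GrVa}. Shelah and Vasey \cite{ShVa} proved the conjecture from large cardinals, and a recent preprint of OpenAI \cite{OAI} proves it in ZFC. Esp\'indola \cite{Es} has announced a version for accessible categories with directed colimits under the Singular Cardinal Hypothesis. Here we prove the metric conjecture in ZFC.

\begin{maintheorem}
For every infinite cardinal $\ell$ there is a cardinal $H(\ell)$ with the following property. Let $\K$ be an MAEC in a language $L$, with $|L|+LS(\K)\le\ell$, which is categorical in some density character $\ge H(\ell)$. Then:
\begin{enumerate}
\item $\K$ is categorical in every density character $\ge H(\ell)$.
\item The models of density character $\ge H(\ell)$ have amalgamation and joint embedding, and none of them is maximal.
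\item If $\dc(M)=\nu\ge H(\ell)$, then $(\nu,\theta)$-limit models over $M$ exist for every limit ordinal $\theta<\nu^+$, and all of them are isomorphic over $M$.
\end{enumerate}
\end{maintheorem}

As in \cite{OAI}, the proof gives no explicit value for the threshold. An abstract elementary class is an MAEC with the discrete metric, so the discrete theorem is a special case. We know of no reduction in the other direction. Boney's passage to dense substructures \cite{Bo} does not preserve categoricity. Moreover, the discrete proof runs through a minimal type and its pregeometry, and the class of Hilbert spaces already has no minimal types.

The plan is as follows. We first show that short tuples in large models have well-behaved types, even without amalgamation. Continuity of types is not available, but every type of an element lies at distance zero from a \emph{rigid} type, and rigid types are continuous along chains. Given a rigid type we build \emph{thin cubes}: finite systems of models over independent realizations of the type, in which each model is atomic over those below it. The main technical point is that thin cubes are closed under completed directed unions. Gluing them produces arbitrarily large models dominated by an independent family. These show that no nonalgebraic type is orthogonal to a proper extension, and it follows that every large model is generated by thin cubes. No geometry is involved.

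\emph{Note}: independent cubes of models come from Shelah's work on excellence \cite{Sh87}; see also \cite{ShVa}. The use of order to bound splitting, the calculus of isolation, and tree arguments for the density of isolated types are classical \cite{ShCT}. Deriving tameness from Ehrenfeucht--Mostowski models goes back to \cite{Sh394}, and Lemma~\ref{approx} adapts an argument of the kind used in \cite{GrVas}. Several ideas have discrete counterparts in \cite{OAI}, to which we give credit: types obtained from two categoricity cardinals, bounded testing and placement at cardinals of countable cofinality, cubes with marked elements, and a tree argument which keeps only boundary maps in a common model. We use no result of \cite{OAI} or \cite{Es}.

\section{Basic facts on Metric AECs}

\subsection{The setting}

We use the definition in \cite{ViZa}. Structures are complete metric spaces with continuous interpretations of the symbols. We write $\dc$ for density character, and call it \emph{density} for short.

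\begin{definition}
An \emph{MAEC} is a class $\K$ of $L$-structures with a partial order $\prec$ refining the substructure relation, both closed under isomorphism, such that:
\begin{enumerate}
\item The completion of the union of a $\prec$-chain carries a unique structure in $\K$ extending its terms. Every term is $\prec$ this structure, which is $\prec N$ whenever all terms are $\prec N$.
\item If $M_1\subseteq M_2\prec M_3$ and $M_1\prec M_3$, then $M_1\prec M_2$.
\item There is a cardinal $LS(\K)$ such that every $A\subseteq M\in\K$ lies in some $N\prec M$ with $\dc(N)\le\dc(A)+LS(\K)$.
\end{enumerate}
\end{definition}

A \emph{submodel} is a $\prec$-substructure, and an \emph{embedding} is an isomorphism onto a submodel. Axiom (1) extends to directed systems of embeddings \cite[\S2]{LiRo}, and we call the colimit the \emph{completed union}. A \emph{categoricity cardinal} is a density in which $\K$ has exactly one model up to isomorphism.

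Let $M\prec N$ have density $\nu$. Then $N$ is \emph{universal} over $M$ if every extension of $M$ of density $\nu$ embeds in $N$ over $M$. It is a \emph{$(\nu,\theta)$-limit} over $M$ if it is the completed union of a continuous chain of length $\theta$ which starts at $M$ and has universal successor steps.

\begin{assumption}
Until Subsection~\ref{uniform}, $\K$ is an MAEC with unboundedly many categoricity cardinals, and $\ell=|L|+LS(\K)+\aleph_0$.
\end{assumption}

The letters $\kappa,\chi,\sigma$ denote cardinals $\ge\ell$. A \emph{$\kappa$-tuple} is a tuple with at most $\kappa$ entries. We do not distinguish a set from a tuple enumerating it.

\subsection{Blueprints}

\begin{definition}
A \emph{blueprint of size $\sigma$} is a functor $\Psi$ from linear orders and order embeddings to $\K$ such that $\Psi(I)$ is the completed union of the $\Psi(u)$ for finite $u\subseteq I$, and $|I|\le\dc(\Psi(I))\le|I|+\sigma$.
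\end{definition}

For $u\subseteq I$ we regard $\Psi(u)$ as a submodel of $\Psi(I)$. If $a\subseteq\Psi(u)$, then $u$ is a \emph{support} of $a$. Every element has a countable support. If $\pi$ is an order embedding defined on a support of $a$, we write $\pi(a)$ for $\Psi(\pi)(a)$ and call it \emph{similar} to $a$. We often use that linear orders can be amalgamated.

\begin{fact}[Morley's method \cite{Mo2}]\label{extract}
Suppose that for arbitrarily large $\lambda$ we are given models $D_u$ of density $\le\sigma$, increasing with $u\in[\lambda]^{<\omega}$, and distinct tuples $a_i\in D_{\{i\}}^{\sigma}$. Then there is a blueprint $\Psi$ of size $\sigma$, with similar tuples $a_i\subseteq\Psi(\{i\})$, such that for each finite $u$ the system $((\Psi(v))_{v\subseteq u},(a_i)_{i\in u})$ is isomorphic to one occurring in the data. One may also carry along finitely many distinguished submodels of $D_u$, increasing with $u$, and $\sigma$ constants from $D_\emptyset$.
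\end{fact}
\begin{prf}{Fact \ref{extract}}
Enumerate each $D_u$ in length $2^\sigma$, allowing repetitions. Colour $u$ by the isomorphism type of the enumerated system $(D_v)_{v\subseteq u}$ with all its distinguished objects. There is only a set of colours. By the Erd\H os--Rado theorem we can choose colours $d_0,d_1,\dots$ so that, for each $n$, there are arbitrarily large sets whose $k$-element subsets have colour $d_k$ for all $k\le n$. These colours describe a functor on finite orders, which we extend by completed unions. In some coordinate, $a_i$ and $a_j$ are at a fixed positive distance for all $i<j$. This gives the lower bound on density.
\end{prf}

We fix a blueprint $\Phi$ of size $\ell$.

\subsection{Types without amalgamation}

\begin{theorem}\label{types}
For every $\kappa$ there is a categoricity cardinal $\lambda(\kappa)$ with the following properties. Call a model \emph{$\kappa$-large} if its density is at least $\lambda(\kappa)$. For $\kappa$-tuples $a\subseteq M$, $a'\subseteq M'$ in $\kappa$-large models, write $a\equiv a'$ if some $\kappa$-large submodels containing them embed in a common model so that $a$ and $a'$ are identified.
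\begin{enumerate}
\item $\equiv$ is an equivalence relation. Raising $\lambda(\kappa)$ to a larger categoricity cardinal only restricts its domain.
\item (Saturation) If $a\equiv a'$ and $b'\subseteq M'$ is a $\kappa$-tuple, then $ab\equiv a'b'$ for some $b\subseteq M$.
\end{enumerate}
\end{theorem}
\begin{prf}{Theorem \ref{types}}
A \emph{pattern} is a pair $t=(u,a)$, where $u$ is an order of size $\le\kappa$ and $a\subseteq\Phi(u)$ is indexed by an ordinal $<\kappa^+$. Up to isomorphism there are at most $2^\kappa$ patterns. The \emph{representatives} of $t$ are the pointed models isomorphic to $(\Phi(I),a)$ for some $I\supseteq u$. Any set of representatives of $t$ embeds in a single one. Write $t\le t'$ if every representative of $t$ embeds in some representative of $t'$. This is a preorder.

By amalgamating one counterexample for each $t'\not\ge t$, we find a representative $X_t$ of $t$ such that
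\begin{equation}\label{test}
\text{if $X_t$ embeds in a representative of $t'$, then $t\le t'$.}
\end{equation}
Let $\sigma\ge2^\kappa$ bound the densities of all $X_t$. Let $Y_t$ be a representative of $t$ of density $\le2^\sigma$ in which all representatives of density $\le\sigma$ embed. Let $\lambda=\lambda(\kappa)>2^\sigma$ be a categoricity cardinal.

\emph{Above every pattern there is a maximal one.} Otherwise we build a strictly increasing sequence of patterns $(t_i:i<(2^\kappa)^+)$, which is absurd. We build it together with a chain of pointed models of density $\lambda$, the $i$th of which is a representative of $t_i$ containing $X_{t_i}$. At successors use the definition of $\le$. At a limit, the completed union is isomorphic to $\Phi(\lambda)$. So it represents some pattern $t$, which by \eqref{test} lies above the earlier ones. Enlarge it to contain $X_t$.

Call $a$ \emph{settled} in $M$ if some $Y_t$, with $t$ maximal, embeds in $(M,a)$.

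\emph{Every $\kappa$-tuple in the model of density $\lambda$ is settled.} Let $P_0$ have density $\lambda$, and take a categoricity cardinal $\lambda'\ge2^\lambda$. Any one $\kappa$-tuple in a model of density $\lambda'$ becomes settled in an extension of that density. By iterating, we embed $P_0$ in $\Phi(\lambda')$ so that all $\kappa$-tuples of $P_0$ are settled there. Let $u\subseteq\lambda'$ be a support of $P_0$ of size $\lambda$. Form $u'$ from $u$ by inserting a copy of $(2^\sigma)^+$ immediately below each element and at the end, and put $P_1=\Phi(u')$. If $v\subseteq\lambda'$ has size $\le2^\sigma$, then $u\cup v$ embeds in $u'$ over $u$. Hence all $\kappa$-tuples of $P_0$ are settled in $P_1$, which has density $\lambda$. Repeat this $\kappa^+$ times. The union has the required property, and categoricity in $\lambda$ finishes the claim.

So every $\kappa$-tuple $a$ in a $\kappa$-large $M$ is settled, say by $Y_t$. Let $M_1\prec M$ contain $a$ and have as density a categoricity cardinal $\ge\lambda$. Once enlarged to contain the copy of $Y_t$, it represents a pattern $\ge t$, and that pattern is $\le t$ by maximality. Thus
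\begin{equation}\label{back}
(M_1,a)\text{ embeds in a representative of }t.
\end{equation}
By \eqref{test} and \eqref{back}, if $s$ is maximal and $X_s$ embeds in $(M,a)$, then $s$ is equivalent to $t$ in the preorder. So the class of $t$ is an invariant of $(M,a)$, and embeddings preserve it. By \eqref{back}, any two such $(M_1,a)$ with the same invariant embed in a common pointed model. Therefore $\equiv$ is equality of invariants, and (1) follows.

For (2), let $Y_t$ embed in $(M,a)$ and $X_s$ in $(M',a'b')$, with $s,t$ maximal. By \eqref{back}, the model $X_s$ pointed by $a'$ embeds in a representative of $t$. As it has density $\le\sigma$, it embeds in $Y_t$, hence in $(M,a)$. Let $b$ be the image of $b'$.
\end{prf}

We take $\lambda(\kappa)$ nondecreasing. The \emph{type} of $a$ is its $\equiv$-class. We write $a\equiv_Ea'$, or $\tp(a/E)=\tp(a'/E)$, for $aE\equiv a'E$. A map is \emph{elementary} if it preserves the type of its domain. Embeddings between $\kappa$-large models preserve types of $\kappa$-tuples. Elementary maps are isometric, and by axiom (2) an elementary map whose domain is a submodel is an embedding. For any blueprint, similar tuples in large enough models have the same type.

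Let $\monster$ be the union of the $\Phi(\alpha)$ over all ordinals $\alpha$. It realizes every type over every subset. We do not claim that its elementary maps extend to automorphisms.

\begin{lemma}\label{stable}
\begin{enumerate}
\item There are at most $\nu^\kappa$ types of $\kappa$-tuples over a set of size $\nu\ge\kappa$.
\item There is a cardinal $o(\kappa)$ such that no $\kappa$-large model contains $\kappa$-tuples $(a_i:i<o(\kappa))$, of a common length, with $a_ia_j\not\equiv a_ja_i$ for all $i<j$.
\end{enumerate}
\end{lemma}
\begin{prf}{Lemma \ref{stable}}
(1) Work in $\monster$. Over a set of $\nu$ ordinals, a set of $\kappa$ ordinals has at most $\nu^\kappa$ possible order types, and it supports at most $2^\kappa$ such tuples.

(2) Otherwise apply Fact~\ref{extract} with $\kappa$-large models $D_u$. In the resulting $\Psi(I)$, the pairs $a_ia_j$ with $i<j$ have one type, and those with $i>j$ have another. Put $\nu=2^\kappa$, and let $I$ be a long order containing a set of size $\nu$ with more than $\nu$ cuts realized in $I$. This contradicts (1).
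\end{prf}

\section{Locality and Independence Notions}

In this section we collect the tools for the construction: an extension theorem for maps, an independence notion, and a substitute for continuity of types.

\subsection{Extending locally elementary maps}

\begin{lemma}[Compactness]\label{compact}
Let $S\subseteq\monster$ be a set and $\kappa\le\chi$. Suppose that a type $p_e$ of a $\kappa$-tuple over $e$ is given for each $e\in S^\chi$. If for every $S_0\subseteq S$ of size $\le2^\chi$ the $p_e$ with $e\subseteq S_0$ have a common realization, then all $p_e$ have a common realization.
\end{lemma}
\begin{prf}{Lemma \ref{compact}}
Take $\lambda$ so that $\Phi(\lambda)$ contains $S$ and is $(|S|+2^\chi)$-large. Form $I$ from $\lambda+1$ by inserting a copy of $\kappa^+$ immediately below each element. Let $W$ be the set of pairs $(c,e)$ with $c\subseteq\Phi(I)$ and $c\models p_e$. Let $Z$ be an elementary submodel, of size $2^\chi$, of a large initial segment of the universe. We require that $Z$ be closed under $\chi$-sequences, include $2^\chi+1$, and contain $S,\lambda,I,W$ and the function $u\mapsto\Phi(u)$ on subsets of $I$. Then $S\cap Z\subseteq\Phi(\lambda\cap Z)$.

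Let $c'\subseteq\Phi(v)$ realize $p_e$ for all $e\subseteq S\cap Z$, where $v\subseteq\lambda$ and $|v|\le\kappa$. Let $\pi$ fix $\lambda\cap Z$ and send each $\alpha\in v\setminus Z$, preserving order, into the copy of $\kappa^+$ below the least ordinal of $Z$ above $\alpha$. Then $\pi[v]\in Z$, so $c=\pi(c')\in Z$. For $e\in S^\chi\cap Z$ the tuples $ce$ and $c'e$ are similar, so $(c,e)\in W$. By elementarity this holds for all $e\in S^\chi$. Finally copy $c$ into $\monster$ over $S$.
\end{prf}

Below, $Q$ is always a dense order without endpoints, and $U\times Q$ is the sum of $U$ copies of $Q$.

\begin{definition}[Standard sets]
Let $\Psi$ be a blueprint with sub-blueprints $\Psi_1,\dots,\Psi_k$. Let $w_1,\dots,w_k\subseteq\{1,2,3\}$ and $X_0\subseteq\Psi(\emptyset)$. For $I=I_1+I_2+I_3$ put
\[X=X_0\cup\bigcup_{l\le k}\Psi_l\Bigl(\bigcup_{j\in w_l}I_j\Bigr).\]
Its type is computed in $\Psi(I+J)$ for any long enough $J$. If each $I_j$ has the form $U_j\times Q$, any elementary copy of $X$ is a \emph{$Q$-standard set} for $\Psi$.
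\end{definition}

\begin{lemma}\label{standard}
For every $\kappa$ there is $\chi=\chi(\kappa)\ge\kappa$ with the following property. Let $X$ be $Q$-standard for a blueprint of size $\le\kappa$, where $Q$ is $\chi^+$-saturated. If $\kappa$-tuples $c,c'$ satisfy $c\equiv_ec'$ for every $\chi$-tuple $e\subseteq X$, then $c\equiv_Xc'$.
\end{lemma}
\begin{prf}{Lemma \ref{standard}}
By saturation we may work in $\Psi(I+J)$. Let $v$ be a support of $cc'$ of size $\le\kappa$. The \emph{configuration} consists of the data $\Psi,\Psi_l,w_l,X_0$, the order $v$ with its division among $I_1,I_2,I_3,J$, the tuple $cc'\subseteq\Psi(v)$, and the set of cuts of $v$ realized in each $I_j\setminus v$. Up to isomorphism there is only a set of configurations.

Call a configuration \emph{bad} if it occurs with $c\not\equiv_{X'}c'$ for some orders $I'_1,I'_2,I'_3,J'$ and the corresponding set $X'$. Choose one occurrence of each bad configuration, and let $\chi$ bound the sizes of the chosen $I'_j$ and $X'$.

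Suppose that $c\not\equiv_Xc'$, so that our configuration is bad. Each cut of $v$ realized in $I_j\setminus v$ contains an interval of a copy of $Q$. Hence the chosen $I'_j$ embed in the $I_j$ over $v$. The image of $X'$ is a $\chi$-tuple in $X$ which distinguishes $c$ from $c'$.
\end{prf}

We take $o(\kappa)$ and $\chi(\kappa)$ nondecreasing.

\begin{definition}[Special cardinals]
A cardinal $\mu>\ell$ is \emph{special} if it has cofinality $\omega$ and is closed under $\kappa\mapsto2^\kappa,\lambda(\kappa),o(\kappa),\chi(\kappa)$. Every special cardinal has \emph{rank} $0$. A special cardinal has rank $m+1$ if it is a limit of cardinals of rank $m$. It has \emph{infinite rank} if it has every finite rank.
\end{definition}

Taking suprema of $\omega$-sequences shows that there are arbitrarily large cardinals of infinite rank. From now on $\mu$ is special. When we work \emph{at level $\mu$}, a \emph{small} set is one of cardinality $<\mu$, and models have density $\ge\mu$ unless we say otherwise. All small tuples then have types, and saturation holds for them. A map is \emph{$\mu$-elementary} if its restrictions to small sets are elementary. A model is \emph{huge} if its density is at least some larger special cardinal; $\monster$ also counts as huge.

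\begin{definition}[Tame sets]
A subset $S$ of a model is \emph{$(\kappa,\chi)$-tame} if every small $E\subseteq S$ lies in a small $E^+\subseteq S$ with this property: two $\kappa$-tuples that are equivalent over every $\chi$-tuple from $E^+$ are equivalent over $E$. It is \emph{tame} if for every $\kappa<\mu$ it is $(\kappa,\chi)$-tame for some $\chi<\mu$.
\end{definition}

By saturation, the property asked of $E\subseteq E^+$ depends only on the type of $E^+$. Small sets are tame. Every model is $(\kappa,\chi(\kappa))$-tame. Indeed, let $Q$ be small and $\chi(\kappa)^+$-saturated. Then $E$ has an elementary copy supported on some $U\times Q$ with $U$ small, and we can copy the standard set $\Phi(U\times Q)$ back over $E$.

\begin{proposition}[Extension]\label{ext}
Let $\dc(N)=\mu$, let $S\subseteq N$ be tame, let $P$ be huge, and let $h:S\to P$ be $\mu$-elementary. Then $h$ extends to an embedding $N\to P$.

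Suppose moreover that $S$ is $(\kappa,\chi)$-tame, where $\kappa,\chi<\mu$, and that $\kappa$-tuples $c\subseteq N$, $c'\subseteq P$ satisfy $ce\equiv c'h(e)$ for all $\chi$-tuples $e\subseteq S$. Then the embedding can be chosen to send $c$ to $c'$.
\end{proposition}
\begin{prf}{Prop. \ref{ext}}
First, $h\cup(c\mapsto c')$ is $\mu$-elementary. For, given a small $E\subseteq S$, choose $c^*\subseteq N$ with $c^*E^+\equiv c'h(E^+)$. Tameness gives $c^*\equiv_Ec$.

Let $d\subseteq N$ be small, and let $\chi'\ge|cd|$ be a small tameness bound for tuples of length $|cd|$. As $P$ is huge, we may copy $h[S]\cup c'$ into $\monster$ and copy a realization back. So Lemma~\ref{compact} gives $d'\subseteq P$ with $cde\equiv c'd'h(e)$ for all $\chi'$-tuples $e\subseteq S$. By the first paragraph, $h\cup(cd\mapsto c'd')$ is $\mu$-elementary.

Write $N$ as the completed union of an $\omega$-chain of small submodels, and add them to the domain one at a time. The resulting embedding of $N$ extends $h\cup(c\mapsto c')$, because all distances are preserved.
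\end{prf}

\subsection{Invariant types}

\begin{definition}
An \emph{invariant type} $q$ with \emph{base} $B\subseteq\monster$ assigns to each set $E\subseteq\monster$ a type $q|E$ over $E$. The assignment must be compatible with restriction and with all elementary maps fixing $B$.
\end{definition}

Invariant types can be transported along elementary maps defined on their bases. So $q|E$ makes sense for small subsets $E$ of any model containing a specified elementary copy of a small base. We then say that $q$ is \emph{based} in that model. For an arbitrary subset $S$, we write $c\models q|S$ if $c\models q|E$ for all small $E\subseteq S$.

\begin{proposition}\label{invariant}
\begin{enumerate}
\item Let $M\prec N$ and let $c\subseteq N$ be a $\kappa$-tuple, $\kappa<\mu$. There is a unique invariant type $q=\inv(c/M)$ based in $M$ with $c\models q|M$. It has a base in $M$ of size at most $\beta(\kappa):=\chi(\kappa)+o(\chi(\kappa))$.
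\item (Symmetry) If $E$ contains bases of $p$ and $q$, $a\models p|E$ and $b\models q|Ea$, then $a\models p|Eb$.
\item (Satisfiability) If $q$ is a type of small tuples based in $M\prec N$, and $y\subseteq N$ is small, then $q|y$ is realized in $M$.
\end{enumerate}
\end{proposition}
\begin{prf}{Prop. \ref{invariant}}
(1) Put $\chi=\chi(\kappa)$. There is $B\subseteq M$ of size $\le\beta(\kappa)$ such that $e\equiv_Be'$ implies $ce\equiv ce'$ for $\chi$-tuples $e,e'\subseteq M$. Otherwise choose $e_i,e'_i,c_i\subseteq M$ for $i<o(\chi)$ so that, with $B_i$ the set of earlier choices,
\[e_i\equiv_{B_i}e'_i,\qquad ce_i\not\equiv ce'_i,\qquad c_i\equiv_{B_ie_ie'_i}c.\]
For $i<j$ we get $c_ie_j\equiv c_ie'_j$ and $c_je_i\not\equiv c_je'_i$, against Lemma~\ref{stable}(2).

Identify $B$ with a copy in $\monster$. For a $\chi$-tuple $e\subseteq\monster$, choose $e^*\subseteq M$ with $e^*\equiv_Be$, and let $p_e$ be the type of those $x$ with $xe\equiv ce^*$. Every set of size $2^\chi$ has a copy in $M$ over $B$. So by Lemma~\ref{compact}, the $p_e$ with $e$ in any given set have a common realization. Given $E\subseteq\monster$, choose a standard set $E^+\supseteq E$ as in Lemma~\ref{standard}. Let $q|E$ be the type over $E$ of a common realization of the $p_e$, $e\subseteq E^+$. By that lemma it does not depend on the realization. It does not depend on $E^+$, since one realization serves for two choices. Thus $q$ is invariant over $B$. For small $E\subseteq M$ we can take $E^+\subseteq M$, so $c\models q|M$.

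Two types as in (1) agree on all $\chi$-tuples, by invariance and the saturation of $M$. By Lemma~\ref{standard} they agree everywhere.

(2) In $\monster$, choose a long sequence with $a_i\models p|Ea_{<i}b_{<i}$ and $b_i\models q|Ea_{\le i}b_{<i}$. For $i<j$ we have $a_ib_j\equiv_Eab$ and $a_j\models p|Eb_i$. Lemma~\ref{stable}(2), applied to the tuples $a_ib_iE$, gives $i<j$ with $a_ib_j\equiv_Ea_jb_i$.

(3) Let $E\subseteq M$ be small and contain bases of $q$ and $p=\inv(y/M)$. Choose $a\subseteq M$ realizing $q|E$. Since $y\models p|Ea$, symmetry gives $a\models q|Ey$.
\end{prf}

Every invariant type of $\kappa$-tuples is of the form $\inv(c/M)$ at a high enough level. So it is coded by a set and has a base of size $\le\beta(\kappa)$. By tameness, the relation $c\models q|M$ can be tested on $\chi(\kappa)$-tuples and does not depend on the level.

Put $\theta_0=\beta(\ell)^+$. By (1) we have \emph{local character}: if $(M_i:i\le\theta_0)$ is a continuous chain and $b$ is an element of an extension, then $\inv(b/M_i)$ is eventually constant.

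\subsection{Rigid types}

In this subsection, invariant types are types of single elements. Let $\dist(p|E,q|E)$ be the infimum of the distances between realizations, and put $\dist(p,q)=\sup_E\dist(p|E,q|E)$. By saturation these are pseudometrics. By considering $\inv(ab/M)$ we see that
\begin{equation}\label{lip}
\dist(\inv(a/M),\inv(b/M))\le d(a,b).
\end{equation}
Call $p$ \emph{nonalgebraic} if there is $\varepsilon>0$ such that $d(a,y)\ge\varepsilon$ whenever $a\models p|\{y\}$. If $a\notin M$, then $\inv(a/M)$ is nonalgebraic, with $\varepsilon=d(a,M)$. A type at distance zero from a nonalgebraic type is nonalgebraic.

\begin{lemma}\label{approx}
Let $\mu$ have rank $1$. Let $M$ be the completed union of a chain $(M_i:i<\delta)$, let $b$ lie in an extension of $M$, and let $r$ be based in $M_0$. If $\dist(\inv(b/M_i),r)=0$ for all $i$, then $\dist(\inv(b/M),r)=0$.
\end{lemma}
\begin{prf}{Lemma \ref{approx}}
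Put $q=\inv(b/M)$, and let $B\subseteq M_0$ be a small base of $r$. We may assume that $\delta$ is regular. If $\delta\ge\theta_0$, then $q=\inv(b/M_i)$ for some $i$. So assume $\delta<\theta_0$.

Choose special cardinals $\nu<\nu'<\mu$ with $|B|<\nu$. Choose $E\prec P\prec M$ of densities $\nu$ and $\nu'$, such that $E$ contains $B$ and a base of $q$ of size $\le\beta(\ell)$. Let $W\subseteq\bigcup_iM_i$ be small with $P\subseteq\overline W$. For each $i$ choose $E_i\subseteq M_i$ equivalent to $E$ over $B\cup(W\cap M_i)$. By satisfiability at level $\nu'$, some $b^*\in P$ realizes $q$ over $E\cup\bigcup_iE_i$.

Given $\varepsilon>0$, find $i$ and $b'\in W\cap M_i$ with $d(b',b^*)<\varepsilon$. The type $q|E_i=\tp(b/E_i)$ is at distance zero from $r|E_i$. So $\tp(b'/E_i)$ is within $\varepsilon$ of $r|E_i$. As $E_i\equiv_{Bb'}E$, the type $\tp(b'/E)$ is within $\varepsilon$ of $r|E$. Hence $\dist(q|E,r|E)\le2\varepsilon$. Now apply \eqref{lip} over $E$, at level $\nu$.
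\end{prf}

\begin{definition}
An invariant type $r$ is \emph{rigid} if it has a base $B$ such that $\dist(q,r)=0$ and $q|B=r|B$ imply $q=r$, for every invariant type $q$. When we speak of the base of a rigid type, we mean such a $B$.
\end{definition}

\begin{corollary}[Continuity]\label{cont}
Let $\mu$ have rank $1$, and let $r$ be rigid with small base $B$. Suppose that $b\models r|M_i$ for all members of a directed family of submodels containing $B$. Then $b$ realizes $r$ over their completed union.
\end{corollary}
\begin{prf}{Cor. \ref{cont}}
For chains this is Lemma~\ref{approx}. In general, use induction on the size of the family: an infinite directed set is the union of a chain of smaller directed subsets.
\end{prf}

\begin{proposition}[Existence of rigid types]\label{rigid}
Let $\mu$ have rank $2$ and let $p$ be based in $M$. There is a rigid type $r$, with a small base in $M$, such that $\dist(p,r)=0$.
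\end{proposition}
\begin{prf}{Prop. \ref{rigid}}
Let $B_p$ be a small base of $p$, identified with a copy in $\monster$. Let $\nu$ have rank $1$, with $|B_p|<\nu<\mu$. It suffices to find $r$ in $\monster$ with a base of size $\le2^\nu$, for this base can be copied into $M$ over $B_p$. Suppose there is no such $r$.

At level $\nu$, we build continuous chains of models $M_i\prec N_i$ of density $\nu$, for $i\le\theta_0$, with $B_p\subseteq M_0$ and $b\in N_0$. The types $q_i=\inv(b/M_i)$ will satisfy $q_0=p$, $\dist(q_i,p)=0$ and $q_{i+1}\ne q_i$. This contradicts local character.

Limit stages are handled by Lemma~\ref{approx}. At a successor stage, embed $N_i$ in $\monster$ over $B_p$. As $M_i$ does not witness the rigidity of $q_i$, there is $q\ne q_i$ at distance zero from $q_i$ which agrees with it over $M_i$. Let $M_{i+1}\succ M_i$ contain a base of $q$ of size $\le\beta(\ell)$, and let $b'\models q|M_{i+1}$. By Proposition~\ref{ext}, $N_i$ embeds in $\monster$ over $M_i$ with $b\mapsto b'$. Identify $N_i$ with its image, and let $N_{i+1}$ contain $N_i\cup M_{i+1}$.
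\end{prf}

\section{Cubes: the core of the proof}

After recalling the calculus of isolation, we define cubes and study their boundaries. We then construct thin cubes by induction on their dimension.

\subsection{Isolation}

\begin{definition}
A small set $E\subseteq S$ \emph{isolates} the small tuple $c$ over $S$ if $\tp(c/E)$ has a unique extension to every small $E'$ with $E\subseteq E'\subseteq S$. A set is \emph{atomic} over $S$ if all its small tuples are isolated over $S$. For $S\subseteq S'$, write $S\sqsubseteq S'$ if for all small $E\subseteq S$ and $y\subseteq S'$ there is $y^*\subseteq S$ with $y^*\equiv_Ey$.
\end{definition}

By saturation, a set which isolates $c$ also isolates its subtuples.

\begin{lemma}\label{iso}
\begin{enumerate}
\item If $S\sqsubseteq S'$ and $E$ isolates $c$ over $S$, then $E$ isolates $c$ over $S'$.
\item (Gluing) Let $S\sqsubseteq S'$ and let $A\supseteq S$ be atomic over $S$. If $\mu$-elementary maps of $A$ and $S'$ into one model agree on $S$, then their union is a $\mu$-elementary map.
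\item If $S\subseteq S'\subseteq S''$ and each set is atomic over the previous one, then $S''$ is atomic over $S$.
\item Let $N\supseteq S$ have density $\mu$ and be atomic over $S$. Every $\mu$-elementary $h:S\to P$ extends to an embedding $N\to P$. If $P$ has density $\mu$ and is atomic over $h[S]$, then $h$ extends to an isomorphism.
\item (Domination) Let $M\subseteq S\subseteq N$, with $N$ atomic over $S$, and let $p$ be based in the model $M$. If $e\models p|S$, then $e\models p|N$.
\end{enumerate}
\end{lemma}
\begin{prf}{Lemma \ref{iso}}
An elementary map $Ey\to Ey^*$ fixing $E$ matches up the extensions of $\tp(c/E)$. This proves (1), and (2) follows. For (3), if $E'$ isolates $c$ over $S'$ and $E$ isolates $E'$ over $S$, then $E$ isolates $cE'$ over $S$.

For (4), suppose that $h\cup(c\mapsto c')$ is $\mu$-elementary and that $E$ isolates $cd$. Choose $d'$ with $c'd'h(E)\equiv cdE$. Then $h\cup(cd\mapsto c'd')$ is $\mu$-elementary. Now proceed in $\omega$ steps as in Proposition~\ref{ext}, going back and forth for the second assertion.

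For (5), satisfiability gives $S\sqsubseteq Se$. Let $E$ isolate $c\subseteq N$ and contain a base of $p$. Take $e'\models p|Ec$, and take $c'$ with $c'e\equiv_Ece'$. By (1) we have $c'\equiv_{Ee}c$, so $e\models p|Ec$.
\end{prf}

Every model is atomic over each of its small subsets. So by (4), an elementary map between small subsets of two models of density $\mu$ extends to an isomorphism.

\subsection{Cubes and their boundaries}

\begin{assumption}
For the rest of this section, $r$ is a rigid nonalgebraic type with base $B$. All levels exceed $|B|$ and have rank $1$.
\end{assumption}

A family $(b_v)_{v\in I}$ is \emph{independent} over a model $M\supseteq B$ if $b_v$ realizes $r$ over $M\cup\{b_w:w\in t\}$ for every finite $t\subseteq I\setminus\{v\}$. By symmetry, it is enough to check this when $t$ precedes $v$ in some fixed linear order of $I$.

\begin{definition}[Cubes]
Let $s$ be a finite set. An \emph{$s$-cube of size $\mu$} is a $\prec$-increasing family $F=(F_t)_{t\subseteq s}$ of models of density $\mu$, together with an elementary copy of $B$ in $F_\emptyset$ and elements $b_v\in F_{\{v\}}$, $v\in s$, such that $b_v\models r|F_{s\setminus\{v\}}$. Its \emph{dimension} is $|s|$. Put
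\[\partial_tF=B\cup\{b_v:v\in t\}\cup\bigcup_{t'\subsetneq t}F_{t'},\qquad\partial F=\partial_sF.\]
The cube is \emph{thin} if every $F_t$ is atomic over $\partial_tF$, at level $\mu$. It is \emph{semithin} if this holds for all $t\ne s$.

A \emph{morphism} $F\to G$ is a compatible family of embeddings $F_t\to G_t$, $t\subseteq s$, respecting $B$ and the $b_v$. We write $F\le G$ if the inclusions form a morphism. A \emph{boundary morphism} $\partial F\to\partial G$ is such a family for $t\ne s$, together with the assignment $b_v\mapsto b_v$.
\end{definition}

For a nonempty downward closed family $\Sigma$ of subsets of $s$, put $F_\Sigma=\bar b\cup\bigcup_{t\in\Sigma}F_t$, where $\bar b=(b_v)_{v\in s}$.

\begin{lemma}\label{retract}
Suppose that $F_{t'}$ is atomic over $\partial_{t'}F$ for all $t'\in\Sigma$, and that $t$ is minimal outside $\Sigma$. Then $\partial_tF\sqsubseteq F_\Sigma$.
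\end{lemma}
\begin{prf}{Lemma \ref{retract}}
We prove the following statement by induction on $|\Sigma|$.
\begin{itemize}
\item[$(*)$] For $v\in s$ and small sets $X_{t'}\subseteq F_{t'}$ ($t'\in\Sigma$), there is an elementary map $\rho$ on $\bar b\cup\bigcup X_{t'}$ with $\rho(b_v)\in F_\emptyset$ and $\rho[X_{t'}]\subseteq F_{t'\setminus\{v\}}$. It fixes $b_w$ for $w\ne v$, and it fixes $X_{t'}$ pointwise when $v\notin t'$.
\end{itemize}
This implies the lemma for $\Sigma$. Indeed, let $E\subseteq\partial_tF$ and $y\subseteq F_\Sigma$ be small, and apply $(*)$ successively for each $v\notin t$. The set $E$ stays fixed. The part of $y$ in $F_{t'}$ ends up in $F_{t'\cap t}$, and $t'\cap t\subsetneq t$.

For $\Sigma=\{\emptyset\}$, statement $(*)$ is the satisfiability of $r$ in $F_\emptyset$. To pass from $\Sigma$ to $\Sigma\cup\{t\}$, let $E\subseteq\partial_tF$ isolate $X_t$ over $\partial_tF$, and hence over $F_\Sigma$. Add $E$ to the sets $X_{t'}$, $t'\subsetneq t$, and take $\rho$ for $\Sigma$. If $v\notin t$, put $X'=X_t$. If $v\in t$, then $\rho[E]\subseteq F_{t\setminus\{v\}}$, and we choose $X'\subseteq F_{t\setminus\{v\}}$ with $X'\rho(E)\equiv X_tE$. In both cases $\rho\cup(X_t\mapsto X')$ is elementary, by isolation.
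\end{prf}

\begin{corollary}\label{bdry}
Let $F,F'$ be semithin $s$-cubes of size $\mu$.
\begin{enumerate}
\item If $F$ is thin, then $F_s$ is atomic over every $F_\Sigma$.
\item A boundary morphism from $\partial F$ to the boundary of any cube defines a $\mu$-elementary map.
\item $\partial F$ and $\partial F'$ are isomorphic. If $F$ and $F'$ are thin, every isomorphism of their boundaries extends to the cubes.
\item If $\partial F\subseteq\partial F'$ through a boundary morphism, then $\partial F\sqsubseteq\partial F'$.
\end{enumerate}
\end{corollary}
\begin{prf}{Cor. \ref{bdry}}
For (1), add the missing $F_t$ one at a time, using Lemma~\ref{retract} and Lemma~\ref{iso}(1),(3). In (2), the map is $\mu$-elementary on $F_\emptyset\cup\bar b$ because $r$ is invariant; glue on the other $F_t$ one at a time. For (3), use (2) and Lemma~\ref{iso}(4), by induction on $|t|$.

For (4) we show the following by induction on $|\Sigma|$, for $s\notin\Sigma$. Given small $X_t\subseteq F'_t$ ($t\in\Sigma$), some elementary $\rho$ fixes $B\bar b$ and each $X_t\cap F_t$, and maps each $X_t$ into $F_t$. For $\Sigma=\{\emptyset\}$, use saturation and the invariance of $r$.

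To add $t$, put $Y=X_t\cap F_t$. Let $E$ isolate $Y$ over $\partial_tF$. Let $E'\supseteq E$ isolate $X_t$ over $\partial_tF'$, and hence over $F'_\Sigma$. Take $\rho$ for $\Sigma$ so that it also fixes $E$ and maps $E'$ into $\partial_tF$. As $\tp(Y/E)$ has a unique extension to $\rho[E']$, we have $YE'\equiv Y\rho(E')$. Choose $X'\subseteq F_t$ with $X'Y\rho(E')\equiv X_tYE'$, and extend $\rho$ by $X_t\mapsto X'$.
\end{prf}

\begin{lemma}\label{build}
Let $1\le n\le\omega$, and suppose that thin cubes of size $\mu$ exist in all dimensions $<n$. Let $B\subseteq M\prec N$ with $\dc(M)=\mu$, and let $(b_v)_{v\in I}$ in $N$ be independent over $M$. There are $F_t\prec N$, for $t\subseteq I$ with $|t|<n$, such that $F_\emptyset=M$ and each $(F_{t'})_{t'\subseteq t}$ is a thin cube. Such a family on a subset of $I$ can be extended to one on $I$.
\end{lemma}
\begin{prf}{Lemma \ref{build}}
Choose $F_t$ by induction on $|t|$. By Corollary~\ref{bdry}(1) and domination, $b_v\models r|F_{t\setminus\{v\}}$ for $v\in t$. So the models already chosen below $t$ form the boundary of a semithin cube. This is isomorphic to the boundary of a thin cube, whose top model embeds in $N$ over it by Lemma~\ref{iso}(4).
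\end{prf}

\subsection{Existence of thin cubes}

Let $G$ be a cube of size greater than $\mu$. A \emph{club} is a cofinal family of subsets of $G_s$ of size $\mu$ which is closed under unions of chains of length $\le\mu$. For $Z\subseteq G_s$ put $G[Z]=(\overline{G_t\cap Z})_{t\subseteq s}$. By the axioms, $G[Z]$ is a cube of size $\mu$ with $G[Z]\le G$, for a club of $Z$.

\begin{proposition}\label{thin}
For every finite $s$, the following hold for all $\mu\le\mu'$ of sufficiently high finite rank.
\begin{enumerate}
\item[(A)] There is a thin $s$-cube of size $\mu$.
\item[(B)] Let $F\le F'$ have size $\mu$, with $F$ thin and $F'$ semithin, and let $G$ be a cube of larger size. A morphism $F\to G$ and a boundary morphism $\partial F'\to\partial G$ which agree on $\partial F$ extend to a morphism $F'\to G$.
\item[(C)] If $G$ is thin of size $\mu'>\mu$, then $G[Z]$ is thin for a club of $Z$ of size $\mu$.
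\item[(D)] A cube of size $\mu'$ which is the completed union of a directed family of thin cubes of size $\mu$ is thin.
\end{enumerate}
\end{proposition}

The proof is by induction on $|s|$ and occupies this subsection. For $s=\emptyset$ every cube is thin, and (B) is Proposition~\ref{ext}. So fix $s\ne\emptyset$ and assume the proposition in lower dimensions. All levels below have sufficiently high rank. We raise the required rank finitely often, so that cofinally many cardinals below a given level satisfy the statements already proved.

The induction hypothesis, applied to proper faces, gives the following.
\begin{enumerate}
\item[(a)] Semithin cubes of size $\mu$ exist, by Lemma~\ref{build} and domination.
\item[(b)] If $F\le F'$ are semithin of size $\mu$ and $G$ is larger, then every boundary morphism $\partial F\to\partial G$ extends to $\partial F'$.
\item[(c)] If $G$ is semithin of size $\mu'>\mu$, then $G[Z]$ is semithin for a club of $Z$.
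\item[(d)] A completed directed union of semithin cubes of size $\mu$, all of whose models have density $\mu'$, is a semithin cube. Here we also use Corollary~\ref{cont}.
\end{enumerate}

Let $\mu_0$ be the least level of the rank needed for (a)--(d). Apply Fact~\ref{extract} to semithin subcubes of size $\mu_0$ of arbitrarily large semithin cubes $G$, with distinct elements $a_i\in G_\emptyset$. We obtain a blueprint $\Psi_s$ of size $\mu_0$ with sub-blueprints $\Psi_t$, $t\subseteq s$. From now on $\mu>\mu_0$. By (d), $\Psi(I)=(\Psi_t(I))_{t\subseteq s}$ is a semithin cube whenever $|I|=\mu$. For any $I$, the set $\partial\Psi(I)$ is defined as for cubes. Put $\chi_\kappa=\chi(\kappa+\mu_0)$.

\begin{lemma}\label{tame1}
Let $F$ be semithin of size $\mu$. Then $\partial F$ is $(\kappa,\chi_\kappa)$-tame for all $\kappa<\mu$. If $|I|=\mu$ and $|J|$ is a larger special cardinal, there is an embedding $F_s\to\Psi_s(I+J)$ which restricts to an isomorphism $\partial F\cong\partial\Psi(I)$.
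\end{lemma}
\begin{prf}{Lemma \ref{tame1}}
Let $Q$ be small and $\chi_\kappa^+$-saturated. By Corollary~\ref{bdry}, $\partial F\cong\partial\Psi(\mu\times Q)$. Each small subset of the latter lies in a small standard set $\partial\Psi(U\times Q)$, so Lemma~\ref{standard} applies. The second assertion follows from Corollary~\ref{bdry} and Proposition~\ref{ext}.
\end{prf}

We call such an embedding a \emph{presentation of $F$ on $I$}, and treat it as an inclusion.

\begin{lemma}\label{tame2}
Let $F\le F'$ have size $\mu$, with $F$ thin and $F'$ semithin. Then $F_s\cup\partial F'$ is $(\kappa,\beta(\chi_\kappa))$-tame for all $\kappa<\mu$. Consequently (B) holds.
\end{lemma}
\begin{prf}{Lemma \ref{tame2}}
Put $\chi=\chi_\kappa$, and let $Q$ be small and $\chi^+$-saturated. Let $E=x\cup y$ be small, with $x\subseteq F_s$ and $y\subseteq\partial F'$. Put $\sigma=(|E|+|Q|)^{\aleph_0}$ and $\theta=(2^\sigma+\beta(\sigma))^+$.

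Present $F$ on $I=(\mu+\theta)\times Q$, where the sum is an ordinal sum, with $J$ of the form $V\times Q$. By (b), the isomorphism $\partial F\cong\partial\Psi(I)$ extends to a boundary morphism $\partial F'\to\partial\Psi(I+I')$. Here $I'=U'\times Q$ with $U'$ well ordered, and by passing to a support we may take $|U'|=\mu$. By Corollary~\ref{bdry} and gluing, the two maps together are $\mu$-elementary on $F_s\cup\partial F'$. So we may work inside $\Psi_s(I+I'+J)$.

Choose $I_0\subseteq I$, $I'_0\subseteq I'$ and $J_0\subseteq J$, each a union of at most $|E|+\aleph_0$ copies of $Q$, such that
\[x\subseteq C:=\Psi_s(I_0+J_0),\qquad y\subseteq Y:=\partial\Psi(I_0+I'_0).\]
Then $C\cup Y$ is $Q$-standard and $|C|\le\sigma$. Let $q=\inv(C/F_s)$. Choose $A\subseteq F_s$ of size $<\theta$ which contains $x$ and a base of $q$. Let it also contain, for each $\chi$-tuple $z\subseteq C$, a base $A_z$ of $\inv(z/F_s)$ of size $\le\beta(\chi)$.

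We can move $I'_0$ into $I$, above the parts in $I$ of the supports of $C$ and $A$. This gives $Y^*\subseteq\partial F$ with $Y^*\equiv_{CA}Y$. As $C\models q|AY^*$, invariance gives $C\models q|AY$.

Put $E^+=A\cup Y$, and let the $\kappa$-tuples $c,c'$ be equivalent over all $\beta(\chi)$-tuples from $E^+$. Choose $C'\models q|E^+cc'$. Then $C'\equiv_{E^+}C$, so $C'\cup Y$ is a standard set containing $E$. Let $e\subseteq Y$ and $z'\subseteq C'$ be $\chi$-tuples, with $z'$ corresponding to $z\subseteq C$. We have $ce\equiv_{A_z}c'e$, so $cez'\equiv c'ez'$ by invariance. By Lemma~\ref{standard}, $c\equiv_{C'Y}c'$, and in particular $c\equiv_Ec'$.

It remains to move $Y$ into $\partial F'$. Let $A_0\subseteq\partial F$ isolate $A$. By Corollary~\ref{bdry}(4), it isolates $A$ over $\partial\Psi(I+I')$, and there is $Y'\subseteq\partial F'$ with $Y'\equiv_{A_0y}Y$. Hence $Y'\equiv_{Ay}Y$, and $A\cup Y'$ serves in place of $E^+$.

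In (B), the union of the two given maps is $\mu$-elementary by gluing, so Proposition~\ref{ext} applies.
\end{prf}

The next lemma moves isolation between levels. Part (2) holds on a whole club, including unions of chains of small cofinality, and this is what we will need.

\begin{lemma}[Reflection]\label{reflect}
Let $G$ be semithin of size $\mu'>\mu$.
\begin{enumerate}
\item If $F\le G$ is semithin of size $\mu$, then every tuple of $F_s$ isolated over $\partial F$ is isolated over $\partial G$.
\item For a club of $Z$ of size $\mu$, the cube $G[Z]$ is semithin, and each tuple of length $<\mu$ from $\overline Z$ which is isolated over $\partial G$ is isolated over $\partial G[Z]$.
\end{enumerate}
In particular, (C) holds.
\end{lemma}
\begin{prf}{Lemma \ref{reflect}}
(1) Let $E$ isolate the $\kappa$-tuple $c$ over $\partial F$. By (c) and Corollary~\ref{bdry}(4), any $c'\equiv_Ec$ is equivalent to $c$ over every $\chi_\kappa$-tuple of $\partial G$. Now use tameness at level $\mu'$.

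(2) Fix $\kappa<\mu$, put $\chi=\chi_\kappa$, and let $Q$ be $\chi^+$-saturated of size $<\mu$. Present $G$ on $I=(\mu'+1)\times Q$. Let $c\subseteq G_s$ be a $\kappa$-tuple isolated over $\partial G$. Suppose that it is supported on $(U\times Q)+J$, where $\mu'\in U$ and $|U|\le\kappa$. We claim that $E_0=\partial\Psi(U\times Q)$ isolates $c$ over $\partial G$.

Let $E\subseteq\partial\Psi(w)$ isolate $c$, where $w\subseteq I$ and $|w|<\mu'$. Let $Q^+\supseteq Q$ be $(|w|+|Q|)^+$-saturated, of size $<\mu'$. We work in $\Psi_s((\mu'+1)\times Q^++J)$. Let $\pi$ be an order embedding which fixes $(U\times Q)+J$ and moves each other point $(\alpha,x)\in w$ into $\{\gamma\}\times Q^+$, below $\{\gamma\}\times Q$, where $\gamma$ is the least member of $U$ above $\alpha$. Put $E'=\pi(E)\subseteq\partial\Psi(U\times Q^+)$. Then $cE'\equiv cE$.

Let $c'\subseteq G_s$ with $c'\equiv_{E_0}c$. By the saturation of $Q$, every $\chi$-tuple of the standard set $\partial\Psi(U\times Q^+)$ is similar, over a support of $cc'$, to one in $E_0$. So Lemma~\ref{standard} gives $c'\equiv_{E'}c$.

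Now let $y\subseteq\partial G$ have size $<\mu'$. Amalgamating orders, we find $I^*\supseteq I$ of size $\mu'$ and $y^*\subseteq\partial\Psi(I^*)$ with $Ey^*\equiv E'y$. By Corollary~\ref{bdry}(4), $\tp(c/E)$ has a unique extension to $Ey^*$. Hence $\tp(c/E')$ has a unique extension to $E'y$, and $c'\equiv_yc$. The claim is proved.

For each $z\in G_s$ fix a countable $U_z\ni\mu'$ such that $z$ is supported on $(U_z\times Q)+J$. For each finite $Z_0\subseteq G_s$ and each $t\subsetneq s$, fix a dense subset of $\Psi_t(\bigcup_{z\in Z_0}U_z\times Q)$ of size $<\mu$. The sets $Z$ which include these dense subsets for all finite $Z_0\subseteq Z$ form a club. For such $Z$ and $c\subseteq\overline Z$, we may take $U$ to be a union of sets $U_z$ with $z\in Z$. Then $E_0\subseteq\partial G[Z]$ and $|E_0|<\mu$. Finally, intersect the club from (c) with the clubs obtained for countably many $\kappa$ cofinal in $\mu$.
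\end{prf}

Call a semithin cube \emph{$\kappa$-thin} if every $\kappa$-tuple in its top model is isolated over its boundary.

\begin{lemma}[Density of isolated types]\label{dense}
\begin{enumerate}
\item Let $G$ be semithin of size $\mu'$, and let $c\subseteq G_s$ and $E\subseteq\partial G$ have size $\le\kappa<\mu'$. Then some $c'\equiv_Ec$ in $G_s$ is isolated over $\partial G$.
\item For every $\kappa<\mu$ there is a $\kappa$-thin cube of size $\mu$.
\end{enumerate}
\end{lemma}
\begin{prf}{Lemma \ref{dense}}
(1) Suppose not. Choose a level $\mu$ with $\kappa<\mu<\mu'$. Put $\nu=2^{\chi_\kappa}$, and let $\theta$ be least with $2^\theta>\nu$. For $\eta\in2^{\le\theta}$ we build semithin cubes $F^\eta$ of size $\mu$ and boundary morphisms $g_\eta:\partial F^\eta\to\partial G$, both increasing and continuous along branches. Start with $F^\emptyset\le G$ such that $c\subseteq F^\emptyset_s$ and $E\subseteq\partial F^\emptyset$, and let $g_\emptyset$ be the inclusion. At limits use (d). By Lemma~\ref{tame1} and Proposition~\ref{ext}, each $g_\eta$ extends to a morphism $f_\eta:F^\eta\to G$. These morphisms need not cohere.

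Consider a node $\eta$ of length $<\theta$. We have $f_\eta(c)\equiv_Ec$, so $g_\eta[\partial F^\eta]$ does not isolate $f_\eta(c)$. By saturation and tameness at level $\mu'$, there are another morphism $f'_\eta\supseteq g_\eta$ and a $\chi_\kappa$-tuple $e_\eta\subseteq\partial G$ with $f'_\eta(c)\not\equiv_{e_\eta}f_\eta(c)$. Choose a semithin $H\le G$ of size $\mu$ through which both morphisms factor, with $e_\eta\subseteq\partial H$. Let $F^{\eta0}$ and $F^{\eta1}$ be copies of $H$ which extend $F^\eta$ through $f_\eta$ and $f'_\eta$ respectively. Let $g_{\eta0}$ and $g_{\eta1}$ be the identifications of their boundaries with $\partial H$.

The $2^\theta$ tuples $f_\eta(c)$, $\eta\in2^\theta$, have distinct types over the union of all the distinguishing tuples. This union has size at most $\nu=\nu^\kappa$, contradicting Lemma~\ref{stable}(1).

(2) Let $F$ be semithin of size $\mu$. A presentation gives a morphism of $F$ into a larger semithin cube $G$. By (1) we can move $F_s$ over $\partial F$ so that the whole of $F_s$ is isolated over $\partial G$. Lemma~\ref{reflect}(2) then gives a semithin $F'\ge F$ of size $\mu$ in which all small tuples of $F_s$ are isolated. Repeat this $\kappa^+$ times, using (d) at limits. Isolation persists by Corollary~\ref{bdry}(4), so the union is $\kappa$-thin.
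\end{prf}

We come to the central step. Put $\chi^*=\beta(\chi_\ell)$. This cardinal does not depend on the level.

\begin{lemma}\label{central}
Let $G$ be the completed union of a chain $(G^i:i<\delta)$ of $\chi^*$-thin cubes of size $\mu'$, where $1\le\delta<\mu'^+$. Then $G$ is thin.
\end{lemma}
\begin{prf}{Lemma \ref{central}}
By (d), $G$ is semithin. Let $c\subseteq G_s$ have length $<\mu'$. We will capture $c$ in a smaller thin cube, one element at a time. Choose elements $a_j\in G^{i(j)}_s$, for $j<\gamma$ with $0<\gamma<\mu'$, such that $i(j)$ is nondecreasing and $c$ lies in the closure of the $a_j$. Choose a level $\mu<\mu'$ above $|c|$, $\gamma$ and $\chi^*$. By Lemma~\ref{dense} there is a $\mu$-thin cube $H$ of size $\mu'$. By Lemma~\ref{reflect} there is a club $\mathcal Z$ such that $H[Z]$ is thin of size $\mu$ for all $Z\in\mathcal Z$.

We build a continuous chain $(Z_j:j\le\gamma)$ in $\mathcal Z$ and increasing morphisms $f_j:H[Z_j]\to G$. For $j<\gamma$, both $f_j$ and $f_{j+1}$ will map into $G^{i(j)}$, and $a_j$ will lie in the range of $f_{j+1}$. To start, identify $\partial H[Z_0]$ with the boundary of a semithin subcube of $G^{i(0)}$, and use Lemma~\ref{iso}(4). At limits take completed unions.

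At a successor step write $G'=G^{i(j)}$ and $a=a_j$, and identify $F=H[Z_j]$ with its image in $G'$. By Lemma~\ref{reflect}(2) there is a $\chi^*$-thin $F^1$ of size $\mu$ with $F\le F^1\le G'$ and $a\in F^1_s$. By (b) and (B), the inclusion $F\to H$ extends to a morphism $k:F^1\to H$. Choose $Z_{j+1}\supseteq Z_j$ in $\mathcal Z$ so that $k[F^1]\le F^2:=H[Z_{j+1}]$. By (b), the restriction of $k^{-1}$ to $k[\partial F^1]$ extends to a boundary morphism $g:\partial F^2\to\partial G'$.

By gluing, $h=\mathrm{id}_{F_s}\cup g$ is $\mu$-elementary on $F_s\cup\partial F^2$. Let $x\subseteq F_s$ and $y\subseteq\partial F^2$ be $\chi^*$-tuples. The tuple $k(a)x$ is isolated over $k[\partial F^1]\sqsubseteq\partial F^2$, and $g$ agrees with $k^{-1}$ on $k[\partial F^1]$. Therefore
\[k(a)\,x\,y\equiv a\,x\,g(y).\]
By Lemma~\ref{tame2} and the second part of Proposition~\ref{ext}, $h$ extends to a morphism $f_{j+1}:F^2\to G'$ sending $k(a)$ to $a$.

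The range of $f_\gamma$ is a thin subcube of $G$ which contains $c$. By Lemma~\ref{reflect}(1), $c$ is isolated over $\partial G$.
\end{prf}

We can now finish the induction. Clauses (B) and (C) have been proved. Clause (A) follows from Lemma~\ref{dense}(2) and Lemma~\ref{central} with $\delta=1$. For families of size $\le\mu$, clause (D) follows from Lemma~\ref{central} by induction on the size of the family. In general, the cube $G$ in (D) is semithin by (d). Each of its $\chi^*$-tuples lies in the completed union of a directed subfamily of size $\le\mu$, which is thin. So $G$ is $\chi^*$-thin, by Corollary~\ref{bdry}(4) or Lemma~\ref{reflect}(1), and thin by Lemma~\ref{central}.\hfill$\square_{\text{Prop. \ref{thin}}}$

\section{Categoricity Transfer}

We fix a special cardinal $\mu$ of infinite rank and work at this level. For every rigid nonalgebraic type $r$ with a small base, thin cubes of size $\mu$ then exist in all dimensions.

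\subsection{Free models}

\begin{definition}
A \emph{thin system} for $r$ on a set $I$ is a family $(F_t)_{t\in[I]^{<\omega}}$, with elements $(b_v)_{v\in I}$, whose restriction to each finite subset of $I$ is a thin cube of size $\mu$. Its completed union is denoted by $F(I)$. A model of this form is \emph{free} for $r$.
\end{definition}

The $b_v$ are uniformly separated, so $\dc(F(I))=|I|+\mu$. Lemma~\ref{build}, and Corollary~\ref{bdry}(3) applied by induction on $|t|$, give the following two facts.
\begin{enumerate}
\item[(F1)] If $F(I)\prec N$ and $(b_v)_{v\in I\cup J}$ in $N$ is independent over $F_\emptyset$, then the system extends to $I\cup J$ inside $N$.
\item[(F2)] Any two extensions of a thin system from $I$ to $I\cup J$ are isomorphic over $F(I)$. Any two thin systems for $r$ on one set are isomorphic.
\end{enumerate}
In particular, every free model embeds in $\monster$.

The next proposition takes the place of the theory of minimal types.

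\begin{proposition}\label{nonorth}
Let $M\prec N\prec\monster$ have density $\mu$, with $M\ne N$. Let $p$ be a nonalgebraic invariant type of an element, based in $M$. Then some $e\in\monster$ realizes $p|M$ but not $p|N$.
\end{proposition}
\begin{prf}{Prop. \ref{nonorth}}
For $q$ based in $M$, and $M\prec P\prec\monster$, write $q\perp P$ if every realization of $q|M$ in $\monster$ realizes $q|P$.

\emph{If $q\perp P$, and $q'$ is rigid with a small base in $M$ and $\dist(q,q')=0$, then $q'\perp P$.} Indeed, let $e'\models q'|M$ and $\varepsilon>0$. There are realizations of $q|M$ and $q'|M$ at distance $<\varepsilon$. By Proposition~\ref{ext} we can move this pair over $M$ so that its second member is $e'$. Its first member then realizes $q|P$, so $\dist(\inv(e'/P),q)\le\varepsilon$ by \eqref{lip}. As $\varepsilon$ is arbitrary, rigidity gives $\inv(e'/P)=q'$.

Suppose that $p\perp N$. By the claim and Proposition~\ref{rigid}, we may assume that $p$ is rigid. Pick $a\in N\setminus M$ and put $r_0=\inv(a/M)$. Let $r$ be rigid, with a small base in $M$, at distance zero from $r_0$. We show that
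\begin{equation}\label{orth}
\text{if $e\models p|M$ and $b\models r|M$, then $e\models p|Mb$.}
\end{equation}
Fix $e$. Lemma~\ref{build}, applied to $p$, gives a model $P\supseteq Me$ atomic over $Me$. Let $a'\models r_0|M$. By Proposition~\ref{ext}, a model containing $Ma'e$ embeds in $\monster$ over $M$ with $a'\mapsto a$. The image of $e$ realizes $p|N$, so $e\models p|Ma'$. By symmetry and domination, $a'\models r_0|P$. Thus $r_0\perp P$, and the claim gives $r\perp P$. Hence $b\models r|Me$, and symmetry gives \eqref{orth}.

Any $M'\prec\monster$ of density $\mu$ which contains the bases of $p$ and $r$ is isomorphic to $M$ over them. By Proposition~\ref{ext}, \eqref{orth} therefore holds for $M'$ as well.

Build a thin system for $r$ in $\monster$ with $F_\emptyset=M$, on a set $I$ so large that $F(I)$ is huge. By saturation, some $e\in F(I)$ realizes $p|M$. We show by induction on $|t|$ that $e\models p|F_t$. If $e\models p|F_t$ and $v\notin t$, then $e\models p|F_tb_v$ by \eqref{orth} for $F_t$. By Corollary~\ref{bdry}(1) and domination, $e\models p|F_{t\cup\{v\}}$. Since $p$ is nonalgebraic, $e$ is at positive distance from $\bigcup_tF_t$. But this union is dense in $F(I)$, a contradiction.
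\end{prf}

\begin{proposition}\label{realize}
Let $N_0\prec N$ with $\mu\le\dc(N_0)<\dc(N)$. Let $r$ be rigid with a small base $B\subseteq N_0$. Then $N$ realizes $r|N_0$.
\end{proposition}
\begin{prf}{Prop. \ref{realize}}
Choose a strictly increasing chain $(N_i:i<\theta_0)$ of submodels of $N$, starting at $N_0$. Choose $Z\subseteq N$ of size $\mu$ such that:
\begin{itemize}
\item $B\subseteq Z$, and $Z$ meets every $N_{i+1}\setminus N_i$;
\item each $\overline{N_i\cap Z}$ is a submodel of density $\mu$;
\item for each $z\in Z$, the set $N_0\cap Z$ contains a small base of $\inv(z/N_0)$.
\end{itemize}
Put $M_i=\overline{N_i\cap Z}$ when $i$ is zero or a successor, and take completed unions at limits $i\le\theta_0$. This is a strictly increasing continuous chain.

We claim that $M_{\theta_0}$ realizes $r|M_0$. Otherwise we build a continuous chain of models $D_i$ of density $\mu$, with increasing embeddings $M_i\to D_i$ which we treat as inclusions. Start with $e\in D_0$ realizing $r|M_0$. At stage $i$ we have $e\notin M_i$, so $p_i=\inv(e/M_i)$ is nonalgebraic. Embed $M_{i+1}$ in $\monster$. By Proposition~\ref{nonorth}, some $e'$ realizes $p_i|M_i$ but not $p_i|M_{i+1}$. By Proposition~\ref{ext}, $D_i$ embeds in $\monster$ over $M_i$ with $e\mapsto e'$. Let $D_{i+1}$ contain its image and $M_{i+1}$. Then $p_{i+1}\ne p_i$ for all $i<\theta_0$, contradicting local character.

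So some $e\in\overline Z$ realizes $r|M_0$. For $z\in Z$ we have $\inv(z/N_0)=\inv(z/M_0)$. Applying \eqref{lip} over $N_0$ and over $M_0$ gives $\dist(\inv(e/N_0),r)\le2d(e,z)$. Hence this distance is zero, and $\inv(e/N_0)=r$ by rigidity.
\end{prf}

Now fix one rigid nonalgebraic type $r$ with a small base. One exists by Proposition~\ref{rigid}. From here on, free means free for $r$.

\begin{theorem}\label{tail}
Every model of density $\ge\mu$ is free. Conclusions (1)--(3) of the Main Theorem hold with $\mu$ in place of $H(\ell)$.
\end{theorem}
\begin{prf}{Theorem \ref{tail}}
We begin with a universality property.
\begin{itemize}
\item[$(\dagger)$] If $F(I)\prec N_1$ and $N_1$ is free, then $N_1$ embeds over $F(I)$ in $F(I\cup J)$, for any $J$ disjoint from $I$ with $|J|=\dc(N_1)$.
\end{itemize}
Since $N_1$ is free, we may assume that $N_1\prec\monster$. By (F1), extend the system in $\monster$ to $I\cup J'$, with $J'$ so large that $F(I\cup J')$ is $|N_1|$-large. By saturation, this model contains an elementary copy of $N_1$ over $F(I)$. The copy lies in $F(I\cup J'')$ for some $J''\subseteq J'$ of size $\dc(N_1)$. Now (F2) gives $(\dagger)$.

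We prove by induction on $\nu\ge\mu$ that all models of density $\nu$ are isomorphic and free. For $\nu=\mu$ this follows from Lemma~\ref{iso}(4), with $I=\emptyset$. Let $\dc(N)=\nu>\mu$. We claim:
\begin{itemize}
\item[$(\ddagger)$] If $N_0\prec N$ and $N_0\prec N_1$, with $\mu\le\dc(N_0)\le\dc(N_1)<\nu$, then $N_1$ embeds in $N$ over $N_0$.
\end{itemize}
By the induction hypothesis, $N_1$ is free and $N_0=F(I)$ for some thin system. Using Proposition~\ref{realize}, choose $b_j\in N$ for $j\in J=\dc(N_1)$, each realizing $r$ over a submodel of density $\dc(N_1)$ that contains $N_0$ and the earlier $b_j$. By (F1) we get $F(I\cup J)\prec N$, and $(\dagger)$ gives $(\ddagger)$.

Any two models of density $\nu$ have isomorphic submodels of density $\mu$. By $(\ddagger)$, a back-and-forth construction of length $\nu$ along dense subsets, with completed unions at limits, extends this to an isomorphism. There is a free model of density $\nu$, so the induction is complete. This proves (1).

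Free models embed in $\monster$, which gives joint embedding and arbitrarily large extensions. Amalgamation follows from $(\ddagger)$, applied in a large extension of one of the two sides. This proves (2).

For (3), write $M=F(I)$ and let $|J|=\nu$. Given a limit ordinal $\theta<\nu^+$, divide $J$ into pieces $J_i$, $i<\theta$, of size $\nu$. By $(\dagger)$, the continuous chain $F(I\cup\bigcup_{k<i}J_k)$, $i<\theta$, has universal steps. So the single model $F(I\cup J)$ is a $(\nu,\theta)$-limit over $M$ for every $\theta$. Two limit models over $M$ of the same length are isomorphic over $M$ by the usual back-and-forth argument, and (3) follows.
\end{prf}

\subsection{The uniform threshold}\label{uniform}

What remains is the usual Hanf number argument.

\begin{theorem}\label{main}
The Main Theorem holds.
\end{theorem}
\begin{prf}{Theorem \ref{main}}
Let $|L|+LS(\K)\le\ell$. A structure belongs to $\K$ exactly when it is the completed union of a $\prec$-directed family of members of $\K$ of density $\le\ell$. Likewise, $M\prec N$ exactly when $N$ is the completed union of such a family and $M$ is the completed union of a directed subfamily. So $\K$ is uniformly definable from the set of isomorphism types of its models and $\prec$-pairs of density $\le\ell$. Up to renaming the language, there is therefore only a set of such classes.

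If the categoricity cardinals of $\K$ are bounded, let $h(\K)$ be their least strict upper bound. Otherwise let $h(\K)$ be the least cardinal from which conclusions (1)--(3) hold; it exists by Theorem~\ref{tail}. Let $H(\ell)$ be the supremum of all the $h(\K)$. A class categorical in some density $\ge H(\ell)$ falls under the second case, and so satisfies (1)--(3).
\end{prf}

\end{document}
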